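\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbL}{{\mathbb L}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbV}{{\mathbb V}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\kbar}{{\bar k}}
\newcommand{\Kbar}{{\bar K}}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
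\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Abelian varieties with many moduli and a conjecture of Tate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a geometrically simple abelian variety of dimension $g$ over
a function field whose field of constants is finitely generated over
$\bbQ$. We prove Tate's conjecture on the Mordell-Weil group of $A$
whenever $A$ depends on more than $g$ moduli. Two moduli suffice if $A$
is of $\GL_2$-type. We deduce cases of the Tate conjecture for divisors
and of Nagao's conjecture. Lowering the bound to $(1-\epsilon)g$ would
prove the Tate conjecture for all surfaces in characteristic zero.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $k$ is a finitely generated subfield of $\bbC$, $\kbar$ is
its algebraic closure in $\bbC$, $\Gamma=\Gal(\kbar/k)$, and $\ell$ is
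an arbitrary prime. We denote by $U$ a smooth, quasi-projective,
geometrically connected $k$-variety and by $K$ its function field.

Let $A$ be an abelian variety over $K$. After shrinking $U$, it extends
to an abelian scheme over $U$, again denoted by $A$, and $A(K)=A(U)$.
The Kummer sequence attaches to each section $s$ a class
$\kappa(s)\in\HH^1(U_\kbar,V_\ell A)$, where $V_\ell A$ is the rational
Tate module. Over $\bbC$, the Lefschetz theorem on $(1,1)$-classes
identifies the span of these classes in terms of Hodge theory. The
arithmetic counterpart of this fact is the following.

\begin{conj}[Tate, see \cite{T1,T2,Qin}]\label{tate}
The map
$$\kappa: A(K)\otimes\bbQ_\ell\to\HH^1(U_\kbar,V_\ell A)^{\Gamma}$$
is surjective.
\end{conj}

If $A$ has no constant part, this says that the rank of $A(K)$ is the
dimension of the right hand side. Recall that the {\it Tate conjecture
for divisors} on a smooth $k$-variety $X$ asserts that
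$\HH^2(X_\kbar,\bbQ_\ell(1))^\Gamma$ is spanned by classes of divisors.
When $X$ is fibred over a base, Conjecture \ref{tate} is the part of
this assertion which is seen neither on the base nor on the generic
fibre.

For isotrivial $A$, Conjecture \ref{tate} follows from the theorems of
Faltings \cite{FW}. For other $A$, it has mostly been obtained from
special properties of the total space. For instance, it holds for
rational elliptic surfaces, and for Jacobians of pencils on the surfaces
with $h^{2,0}=1$ treated by Andr\'e \cite{An} and Moonen \cite{Mo}.
Properties of this kind are lost when $K$ is replaced by a finite
extension.

Our purpose is to prove the conjecture under a hypothesis which involves
only $A_\Kbar$, and so places no restriction on the base. For an abelian
variety $B$ over $\Kbar$, let $\mu(B)$ be its {\it number of moduli}:
the transcendence degree over $k$ of the corresponding point of a moduli
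space of polarised abelian varieties. It is an isogeny invariant, equal
to the generic rank of the period map of any family with geometric
generic fibre $B$.

\begin{thm}\label{main}
Suppose that every simple factor $B$ of $A_\Kbar$ satisfies one of the
following conditions:
\begin{itemize}
\item[(i)] $\mu(B)=0$;
\item[(ii)] $\End(B)\otimes\bbQ$ contains a totally real field of degree
$e\geq 1$, and $\mu(B)>\dim B/e$;
\item[(iii)] $\End(B)\otimes\bbQ$ contains a number field of degree $e$,
and $\mu(B)\geq 2\dim B/e$.
\end{itemize}
Then Conjecture \ref{tate} holds for $A$. In particular, it holds if
$A_\Kbar$ is simple and $\mu(A)>\dim A$.
\end{thm}

Thus the conjecture holds for the generic polarised abelian variety, the
generic Jacobian and the generic hyperelliptic Jacobian of any dimension
$g\geq2$, over every variety dominating the moduli space. It also holds
for every geometrically simple $A$ of $\GL_2$-type (the case $e=\dim A$)
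with at least two moduli.

\begin{cor}\label{divisors}
Let $X\to S$ be a surjective morphism of smooth, projective,
geometrically connected $k$-varieties. Suppose that the generic fibre is
a geometrically connected curve or an abelian variety, and that its
Picard variety satisfies the hypothesis of Theorem \ref{main}. If the
Tate conjecture for divisors holds for $S$, then it holds for $X$.
\end{cor}

We say that $A$ {\it has no unitary part} if its Hodge bundle contains
no non-zero complex local subsystem of the first cohomology of the
fibres. This is so, for example, if the geometric monodromy
representation is absolutely irreducible. In this case we also obtain
the analytic form of the conjecture. Let $k$ be a number field and
$n=\dim U$, and fix models of $U$ and $A$ over a localisation of the
ring of integers. For a prime $\fp$ of norm $q$, put
$$a(\fp)=q^{-n}\sum_{u\in U(\bbF_\fp)}a(A_u),$$
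where $a(A_u)$ is the trace of Frobenius on the first cohomology of the
fibre $A_u$.

\begin{thm}\label{nagao}
Let $k$ be a number field. Suppose that $A$ satisfies the hypothesis of
Theorem \ref{main} and has no unitary part. Let $\chi$ be the character
of $\Gamma$ on $A(U_\kbar)\otimes\bbQ$. Then
$a(\fp)=-\chi(\Frob_\fp)+O(q^{-1/2})$, and
$$\rank A(K)=\lim_{x\to\infty}\frac1x\sum_{N\fp\leq x}-a(\fp)\log N\fp.$$
\end{thm}

The last formula was conjectured by Nagao \cite{Na} for elliptic
surfaces. Rosen and Silverman \cite{RS} derived it from the analytic
form of Tate's conjecture, and so proved it for rational elliptic
surfaces. Conditional extensions to other fibrations are due to Wazir
\cite{Wa} and to Hindry and Pacheco \cite{HP}.

We do not prove Conjecture \ref{tate} in general; in particular we say
nothing about non-isotrivial elliptic curves. The bound $\mu(A)>\dim A$
cannot be improved by a constant factor without settling the case of all
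surfaces.

\begin{prop}\label{sharp}
Let $\epsilon>0$. Suppose that Conjecture \ref{tate} holds for all $U$
and all $A$ with $\End(A_\Kbar)=\bbZ$ and $\mu(A)>(1-\epsilon)\dim A$.
Then the Tate conjecture for divisors holds for every smooth,
projective, geometrically connected surface over $k$.
\end{prop}

The proof of Theorem \ref{main} runs as follows. Galois invariant
classes lie in the weight zero part $W$ of the cohomology group in
Conjecture \ref{tate}. A class of type $(1,-1)$ in $W$ is represented by
a closed $1$-form $\sigma$ on $U$ with values in the Hodge bundle. We
show that if $\sigma$ has a non-trivial component in a non-unitary
summand of the local system, then the family is constant along the
kernel of that component. This is impossible when there are many moduli.
If there is no unitary part, it follows that $W$ has type $(0,0)$ and is
spanned by sections. In general $W$ need not have type $(0,0)$ (see
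Remark \ref{example}). However, its Hodge types are now so restricted
that one can build from $W$ a second abelian scheme $A'$ over $U$, with
a section whose class generates all of $W$. The theorem then follows
from Faltings' description of $\Hom(A',A)$.

\subsection*{Comparison with earlier work:}
The proof of Proposition \ref{closedform} below adapts the method by
which Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} prove the
Ax-Schanuel theorem: one shows that the connection form takes its values
in a fixed Lie subalgebra. The closest applications of this circle of
ideas known to us are Bakker's proof \cite{Ba} of Matsushita's
conjecture on the variation of Lagrangian fibrations, and the results of
Andr\'e, Corvaja and Zannier \cite{ACZ} and of Gao \cite{Ga} on the rank
of the Betti map of a section. The local system underlying $A'$ is of
the kind that occurs in the abelianised unipotent radical of Hain's
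relative Malcev completion \cite{Ha}. For universal families over
Shimura varieties themselves, finiteness theorems for the Mordell-Weil
group were proved by Silverberg \cite{Si} and by Mok and To \cite{MT}.
Theorem \ref{main} allows arbitrary ramified covers of the base, on
which the rank is unbounded.

\section{Preliminaries}
\subsection{Sections and Hodge classes}
Singular cohomology of a $k$-variety means that of its complex points.
In a pure Hodge structure of weight $w$, we call the summand of type
$(p,w-p)$ the part of {\it degree} $p$. A {\it Hodge class} in a mixed
Hodge structure is a rational class in $W_0\cap F^0$.

We use the following facts (see \cite{Sa,Ar}). Let $\bbL$ be a
polarisable variation of rational Hodge structure of weight $w$ on $U$
which admits a lattice. Then $\HH^1(U,\bbL)$ carries a graded
polarisable mixed Hodge structure with weights at least $w+1$. It is
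functorial in $U$ and $\bbL$, and compatible with tensoring by a
constant Hodge structure. For these structures, the Leray spectral
sequence of a smooth projective morphism is a spectral sequence of mixed
Hodge structures.

Let $\bbV$ be the variation with fibres $\HH_1(A_u,\bbQ)$. It has weight
$-1$ and degrees $-1$ and $0$. Let $\sV$ be the associated algebraic
bundle with its Gauss-Manin connection, and $F^0\subset\sV$ the Hodge
subbundle. The connection is regular singular, so horizontal
endomorphisms of $\sV$ are algebraic \cite{D1}. We identify
$\HH^1(U_\kbar,V_\ell A)$ with $\HH^1(U,\bbV)\otimes\bbQ_\ell$. The
classes $\kappa(s)$ are then rational, by the exponential sequence of
$A$. Put
$$W=W_0\HH^1(U,\bbV),\qquad W_\ell=W\otimes\bbQ_\ell,$$
and let $M\subset\HH^1(U,\bbV)$ be the $\bbQ$-span of the classes
$\kappa(s)$ for $s\in A(U_\bbC)$. The next lemma is standard.

\begin{lemma}\label{hodge}
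With this notation,
\begin{itemize}
\item[a)] the degrees of $W$ lie in $\{-1,0,1\}$, and every class of
degree $1$ is represented by a closed algebraic form
$\sigma\in\HH^0(U_\bbC,\Omega^1_U\otimes F^0)$;
\item[b)] $M$ is the space of Hodge classes in $\HH^1(U,\bbV)$;
\item[c)] $W_\ell$ is stable under $\Gamma$, and
$\HH^1(U_\kbar,V_\ell A)/W_\ell$ embeds in $\HH^1(D_\kbar,\bbQ_\ell)$
for some smooth $k$-variety $D$. In particular, $W_\ell$ contains every
$\Gamma$-invariant class.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\pi:\hat A\to U$ be the dual abelian scheme, so that
$\bbV=R^1\pi_*\bbQ(1)$. Multiplication by $2$ acts on
$\HH^i(U,R^j\pi_*\bbQ)$ as $2^j$. Hence $\HH^1(U,\bbV)$ is the
eigenspace for the eigenvalue $2$ in $\HH^2(\hat A,\bbQ(1))$, compatibly
with the Hodge structures and the Galois actions. Let $Y$ be a smooth
projective compactification of $\hat A$ over $k$ whose boundary is a
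normal crossing divisor. By \cite{D2}, $W$ is the intersection of this
eigenspace with the image of $\HH^2(Y,\bbQ(1))$.

This gives the range of degrees, and shows that a class of degree $1$ in
$W$ comes from a holomorphic $2$-form on $Y$. The class vanishes on the
fibres of $\pi$, hence so does the form. The form therefore defines a
section $\sigma$ of
$\Omega^1_U\otimes\pi_*\Omega^1_{\hat A/U}=\Omega^1_U\otimes F^0$. By
the description of the Gauss-Manin connection in \cite{KO}, $\sigma$ is
closed and represents the given class. This proves (a).

A Hodge class in $W$ lifts to a Hodge class on $Y$, so a multiple of it
is the class of a line bundle on $\hat A_\bbC$. This bundle has trivial
class on the fibres, and so defines a section $s$ of
$\Pic^0(\hat A/U)=A$. Its class has component $\pm\kappa(s)$ in
$\HH^1(U,\bbV)$. Conversely, every section comes from such a line
bundle, by pulling back the Poincar\'e bundle. This proves (b).

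Let $D$ be the smooth locus of $Y\setminus\hat A$. Removing a subset of
codimension two from $Y$ does not change $\HH^2$, so we have an exact
sequence
\begin{equation}\label{gysin}
\HH^2(Y_\kbar,\bbQ_\ell(1))\to\HH^2(\hat A_\kbar,\bbQ_\ell(1))\to
\HH^1(D_\kbar,\bbQ_\ell).
\end{equation}
The last group has Frobenius weights $1$ and $2$, and hence no
invariants. This proves (c).
\end{proof}

\subsection{Reductions}

\begin{lemma}\label{reduce}
The space $M$ is spanned by classes of sections defined over $\kbar$,
and Conjecture \ref{tate} holds for $A$ if and only if
$$\HH^1(U_\kbar,V_\ell A)^\Gamma\subset M\otimes\bbQ_\ell.$$
Moreover, let $k'\subset\bbC$ be finitely generated over $k$, and let
$U'\to U_{k'}$ be \'etale, with $U'$ quasi-projective and geometrically
connected. If the conjecture holds for $A_{U'}$, then it holds for $A$.
\end{lemma}

\begin{proof}
A section over $\bbC$ belongs to a family of sections parametrised by a
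connected $\kbar$-variety, and its class is constant in this family.
This gives the first claim. It follows that $\Gamma$ acts on $M$ through
a finite quotient. By averaging, $(M\otimes\bbQ_\ell)^\Gamma$ is the
image of $A(K)\otimes\bbQ_\ell$, which gives the second claim.

The image of $\pi_1(U')$ has finite index in $\pi_1(U)$. So
$\HH^1(U,\bbV)\to\HH^1(U',\bbV)$ is an injective morphism of mixed Hodge
structures. By strictness and Lemma \ref{hodge}(b), $M$ is the inverse
image of the corresponding space for $U'$. This remains true after
tensoring with $\bbQ_\ell$. Since invariant classes pull back to
invariant classes, the last claim follows.
\end{proof}

The conjecture is compatible with products and isogenies. To prove
Theorem \ref{main}, we may therefore assume that
\begin{equation}\label{simple}
\begin{gathered}
A_\Kbar \text{ is simple and satisfies (i), (ii) or (iii),}\\
\text{and all its endomorphisms are defined over } K.
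\end{gathered}
\end{equation}
We do so until the end of section \ref{proof}, and write $g=\dim A$ and
$\mu=\mu(A)$.

\subsection{Decomposition of the local system}\label{setup}
We need three results of Deligne \cite[\S4]{D2}. First, $\bbV$ is a
semisimple local system. Second, the monodromy invariants in $\bbV_u$,
and in $\End(\bbV_u)$, form a Hodge substructure which is independent of
$u$ (the theorem of the fixed part). Third, taking $\HH_1$ of the fibres
is an equivalence between abelian schemes over $U_\bbC$ and polarisable
integral variations of weight $-1$ with degrees in $\{-1,0\}$.

Let $R$ be the algebra of endomorphisms of the local system $\bbV$. It
is semisimple and carries a Hodge structure of weight zero. The actions
$R\otimes\bbV\to\bbV$ and $R\otimes W\to W$ respect the Hodge
structures. The grading of $R_\bbC$ by degree is given by an action of
$\bbC^*$ by algebra automorphisms, and this action fixes the finitely
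many central idempotents. So the centre of $R$ has degree zero, and is
contained in the division algebra $\End(A)\otimes\bbQ$. Hence $R$ is
simple, and so is its commutant, the image of $\bbQ[\pi_1(U,u)]$ in
$\End(\bbV_u)$.

Write $R_\bbC=\prod_\tau\End(N_\tau)$. The grading of $\End(N_\tau)$
comes from a grading of $N_\tau$, unique up to a shift. Put
$\bbV_\tau=\Hom_{R_\bbC}(N_\tau,\bbV_\bbC)$ and
$W_\tau=\Hom_{R_\bbC}(N_\tau,W_\bbC)$. Then
\begin{equation}\label{decomp}
\bbV_\bbC=\bigoplus_\tau N_\tau\otimes\bbV_\tau,\qquad
W_\bbC=\bigoplus_\tau N_\tau\otimes W_\tau,
\end{equation}
and these decompositions respect degrees. Complex conjugation permutes
the summands. Each $\bbV_\tau$ is an irreducible local system. Since the
image of $\bbQ[\pi_1(U,u)]$ is simple, it acts faithfully on
$\bbV_{\tau,u}$. Thus
\begin{equation}\label{kernel}
\text{a loop which acts trivially on }\bbV_\tau
\text{ acts trivially on }\bbV.
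\end{equation}

There are two possibilities for $\tau$. If two degrees occur in
$\bbV_\tau$, we call $\tau$ {\it non-unitary}. Then $N_\tau$ has a
single degree, which we normalise to be $0$, and $\bbV_\tau$ has degrees
$-1$ and $0$. We denote by $h_\tau$ the rank of its part of degree $0$,
so that $0<h_\tau<\rank\bbV_\tau$. If a single degree occurs in
$\bbV_\tau$, we call $\tau$ {\it unitary} and normalise that degree to
be $0$. Then the degrees of $N_\tau$ lie in $\{-1,0\}$. The index $\tau$
is unitary exactly when the part of $F^0$ in the summand $\tau$ is
horizontal, and the conjugate of a unitary index is unitary.

\begin{lemma}\label{bound}
If $\tau$ is non-unitary, then $h_\tau<\mu$.
\end{lemma}

\begin{proof}
In case (i), $F^0$ is horizontal and there is no such $\tau$. Otherwise
let $E$ be the given field of degree $e$. It splits $\bbV_\bbC$ into $e$
eigensystems of rank $2g/e$. Choosing an eigenvector of $E$ in $N_\tau$,
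we embed $\bbV_\tau$ in one of them, preserving degrees. So
$h_\tau<2g/e$, which settles (iii). If $E$ is totally real, each
eigensystem is stable under complex conjugation, and its part of degree
$0$ has rank $g/e$. So $h_\tau\leq g/e$, which settles (ii).
\end{proof}

The argument in the next section has three steps.
\begin{enumerate}
\item[Step 1.] An irreducible local system is trivial along the kernel
of a closed $1$-form which has non-zero class and is not surjective.
\item[Step 2.] $W_\tau$ has degree $0$ if $\tau$ is non-unitary, and has
degrees in $\{0,1\}$ if $\tau$ is unitary.
\item[Step 3.] $W$ is generated, under maps of local systems, by the
class of one section of an auxiliary abelian scheme.
\end{enumerate}

\section{Proof of Theorem \ref{main}}\label{proof}
\subsection{Step 1: The kernel of a closed form}
This step takes place over $\bbC$ and uses no Hodge theory.

\begin{prop}\label{closedform}
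Let $\sE$ be an algebraic vector bundle of rank $r$ on $U_\bbC$ with a
flat connection whose local system $\bbE$ is irreducible. Let $\sigma$
be a closed algebraic $1$-form with values in $\sE$ whose class in
$\HH^1(U,\bbE)$ is non-zero. Suppose that $\sigma:T_U\to\sE$ has generic
rank less than $r$. Then for a general point $u\in U$ there are a smooth
connected variety $Z$, a morphism $j:Z\to U_\bbC$ and a point $z$ over
$u$, such that $j^*\bbE$ is constant and
$dj(T_zZ)\supset\ker\sigma_u$.
\end{prop}

We first construct $Z$. Shrinking $U$ preserves the hypotheses, since
the fundamental group of a dense open subset surjects onto that of $U$.
So we may assume that $\sigma$ has constant rank. Let $P\to U$ be the
frame bundle of $\sE$ and $\phi$ the tautological frame. Define
algebraic $1$-forms $\alpha$ and $\beta$ on $P$, with values in
$\mathfrak{gl}_r$ and $\bbC^r$, by $\nabla\phi=\phi\alpha$ and
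$\sigma=\phi\beta$. The form
$$\omega=\begin{pmatrix}\alpha&\beta\\0&0\end{pmatrix}$$
takes values in the Lie algebra of the affine group
$\Aff_r\subset\GL_{r+1}$. As $\nabla$ is flat and $\sigma$ is closed,
\begin{equation}\label{mc}
d\omega+\omega\wedge\omega=0.
\end{equation}
The subbundle $\ker\omega\subset T_P$ is the horizontal lift of
$\ker\sigma$.

The rational functions on $P$ which are killed by $\ker\omega$ form a
subfield of $\bbC(P)$, algebraically closed in $\bbC(P)$. It is
therefore the pull-back of $\bbC(Q)$ under a smooth surjective morphism
$f:P^\circ\to Q$ with connected fibres, where $P^\circ\subset P$ is a
dense open subset. We have $\ker\omega\subset\ker df$. After shrinking
$P^\circ$, we may assume that $\omega$ has constant rank on $\ker df$.
After shrinking $Q$, we may assume that $f$ is a topological fibre
bundle \cite[Corollaire 5.1]{Ve}. Let $Z$ be a general fibre of $f$, and
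$j:Z\to U_\bbC$ the projection. Then
$dj(T_zZ)\supset\ker\sigma_{j(z)}$ for all $z\in Z$.

\begin{lemma}\label{lie}
The subspace $\fh=\omega(T_zZ)$ is independent of $z\in Z$, and is a Lie
subalgebra.
\end{lemma}

\begin{proof}
Let $v$ be a local holomorphic vector field in $\ker\omega$. By Cartan's
formula and \eqref{mc}, the Lie derivative of $\omega$ along $v$ is
zero. So the flow of $v$ preserves both $\omega$ and $f$. Hence the
morphism $z\mapsto\omega(\ker df_z)$ from $P^\circ$ to a Grassmannian is
constant along this flow. Its coordinates are thus rational functions
killed by $\ker\omega$. They come from $Q$, and so are constant on $Z$.

Now $\omega_{|Z}$ takes values in $\fh$, and so does $d\omega_{|Z}$. By
\eqref{mc}, we get $[\omega(v),\omega(w)]=-d\omega(v,w)\in\fh$ for all
$v,w\in T_zZ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{closedform}]
It remains to show that $j^*\bbE$ is constant. Fix $z\in Z$. On the
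universal cover of $P^\circ$, choose the horizontal frame which agrees
with $\phi$ at $z$. In this frame, let $\Phi$ be the matrix of $\phi$,
and write $\sigma=d\xi$ with $\xi(z)=0$. Then
$$\delta=\begin{pmatrix}\Phi&\xi\\0&1\end{pmatrix}
\qquad\text{satisfies}\qquad \delta^{-1}d\delta=\omega,\quad\delta(z)=1.$$
Continuation of $\delta$ along loops gives a homomorphism
$m:\pi_1(P^\circ,z)\to\Aff_r$. Its linear part is the monodromy of
$\bbE$, and its translation part is a cocycle representing the class of
$\sigma$. Since $\pi_1(P^\circ)\to\pi_1(U)$ is onto, the linear part is
irreducible and the cocycle is not a coboundary.

Let $G$ be the Zariski closure of the image of $m$, and let
$T\cong\bbC^r$ be the group of translations. We claim that $T\subset G$.
Indeed $G\cap T$ is a subspace stable under the monodromy, so it is $0$
or $T$. If it were $0$, then $G$ would have a faithful irreducible
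representation, and so would be reductive. It would then fix a point of
the affine space $\bbC^r$, and the cocycle would be a coboundary.

Let $N$ be the Zariski closure of $m(\pi_1(Z,z))$. As $f$ is a fibre
bundle, $N$ is normal in $G$. Suppose that $j^*\bbE$ is not constant, so
that some element of $N$ has linear part $a\neq1$. Its commutator with
the translation by $v$ is the translation by $(a-1)v$. Thus $[N,T]$ is a
non-zero subspace of $T$. It is stable under $G$, and so equals $T$.
Since $N$ is normalised by $T$, it follows that $T\subset N$, and hence
that
\begin{equation}\label{commutator}
T=[N,T]\subset[N,N].
\end{equation}

Let $H\subset\Aff_r$ be the connected Lie subgroup with Lie algebra
$\fh$, and $\bar H$ its Zariski closure. Along any path in $Z$ which
starts at $z$, the form $\delta^{-1}d\delta$ takes values in $\fh$, so
$\delta$ stays in $H$. Hence $N\subset\bar H$. By a theorem of Chevalley
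\cite[7.8 and 7.9]{Bo}, the Lie algebra of $[\bar H,\bar H]$ is
$[\fh,\fh]$. So by \eqref{commutator}, $\fh$ contains the Lie algebra of
$T$. This means that $\beta:T_zZ\to\bbC^r$ is onto. Therefore $\sigma$
has rank $r$, contrary to our hypothesis.
\end{proof}

\subsection{Step 2: The degrees of $W_\tau$}

\begin{prop}\label{vanishing}
If $\tau$ is non-unitary, then $W_\tau$ has degree $0$.
\end{prop}

\begin{proof}
By complex conjugation, it is enough to show that $N_\tau\otimes W_\tau$
contains no non-zero class $c$ of degree $1$. Suppose that it does.
Choose a linear form on $N_\tau$ such that the resulting projection
$\bbV_\bbC\to\bbV_\tau$ does not kill $c$. This projection comes from a
horizontal algebraic map $\sV\to\sV_\tau$ onto a direct summand, and it
sends $F^0$ onto a subbundle of rank $h_\tau$. By Lemma \ref{hodge}(a),
we obtain a closed algebraic $1$-form $\sigma$ with values in
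$\sV_\tau$, whose class is non-zero and whose rank is at most
$h_\tau<\rank\sV_\tau$.

Apply Proposition \ref{closedform} at a general point $u$. By
\eqref{kernel}, the local system $j^*\bbV$ is constant. By the theorem
of the fixed part, the period map of $A$ is constant on $Z$. Its
differential at $u$ therefore vanishes on $\ker\sigma_u$, a subspace of
codimension at most $h_\tau$. Thus $\mu\leq h_\tau$, which contradicts
Lemma \ref{bound}.
\end{proof}

\begin{lemma}\label{unitary}
If $\tau$ is unitary, then the degrees of $W_\tau$ lie in $\{0,1\}$.
\end{lemma}

\begin{proof}
The degrees of $N_\tau\otimes W_\tau$ lie in $\{-1,0,1\}$. If both $-1$
and $0$ occur in $N_\tau$, the claim follows at once.

Suppose that $N_\tau$ has degree $-1$. Then the projection of $F^0$ to
the summand $N_\tau\otimes\bbV_\tau$ is zero. By Lemma \ref{hodge}(a),
the degree $1$ does not occur in $N_\tau\otimes W_\tau$, and this gives
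the claim.

Suppose finally that $N_\tau$ has degree $0$. Then the complex conjugate
of $N_\tau\otimes\bbV_\tau$ has degree $-1$. By the previous case, the
degree $1$ does not occur in the conjugate of $N_\tau\otimes W_\tau$. So
the degree $-1$ does not occur in $N_\tau\otimes W_\tau$, and the claim
follows again.
\end{proof}

\subsection{Step 3: The auxiliary abelian scheme}

\begin{prop}\label{albanese}
There are an abelian scheme $A'$ over $U_\bbC$, with homology local
system $\bbV'$, and a section $s\in A'(U_\bbC)$, such that the map
$$\Hom_{\pi_1(U)}(\bbV',\bbV)\to\HH^1(U,\bbV),\qquad
\psi\mapsto\psi_*\kappa(s),$$
has image containing $W$.
\end{prop}

\begin{proof}
Put $\bbV'=\Hom_R(W,\bbV)$. This is the kernel of the morphism of
variations
$$W^\vee\otimes\bbV\to(R\otimes W)^\vee\otimes\bbV,\qquad
\lambda\mapsto\big(a\otimes w\mapsto\lambda(aw)-a\lambda(w)\big).$$
It is therefore a polarisable variation of weight $-1$, and it admits a
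lattice. By \eqref{decomp},
$$\bbV'_\bbC=\bigoplus_\tau W_\tau^\vee\otimes\bbV_\tau.$$
If $\tau$ is non-unitary, then $W_\tau^\vee$ has degree $0$ by
Proposition \ref{vanishing}, and $\bbV_\tau$ has degrees $-1$ and $0$.
If $\tau$ is unitary, then $W_\tau^\vee$ has degrees in $\{-1,0\}$ by
Lemma \ref{unitary}, and $\bbV_\tau$ has degree $0$. So the degrees of
$\bbV'$ lie in $\{-1,0\}$, and $\bbV'$ comes from an abelian scheme
$A'$.

Since $R$ is semisimple, $W$ is a projective $R$-module. Hence
$$\HH^1(U,\bbV')=\Hom_R(W,\HH^1(U,\bbV))\subset
W^\vee\otimes\HH^1(U,\bbV),$$
and this is an inclusion of mixed Hodge structures. The inclusion map
$\iota:W\to\HH^1(U,\bbV)$ is $R$-linear and respects the Hodge
structures. It is thus a Hodge class in $\HH^1(U,\bbV')$. By Lemma
\ref{hodge}(b) applied to $A'$, a non-zero multiple of $\iota$ equals
$\kappa(s)$ for some section $s$. For $w\in W$, evaluation at $w$ is a
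map of local systems $\bbV'\to\bbV$, and it sends $\iota$ to $w$.
\end{proof}

\subsection{Algebraicity of the invariant classes}
We use the theorems of Faltings in the following form \cite[Chapter
VI]{FW}. Let $B$ and $B'$ be abelian varieties over a finitely generated
field $L$ of characteristic zero. Then their rational Tate modules are
semisimple representations of $\Gal(\bar L/L)$, and
$$\Hom_L(B',B)\otimes\bbQ_\ell=
\Hom_{\Gal(\bar L/L)}(V_\ell B',V_\ell B).$$

\begin{proof}[Proof of Theorem \ref{main}]
We may assume \eqref{simple}. By Lemma \ref{reduce}, we may also enlarge
$k$ so that the abelian scheme $A'$ and the section $s$ of Proposition
\ref{albanese} are defined over $k$. Let
$$\mathcal H=\Hom_{\pi_1(U_\kbar)}(V_\ell A',V_\ell A).$$
This is a subrepresentation of the representation
$\Hom(V_\ell A',V_\ell A)$ of $\Gal(\Kbar/K)$. The latter is semisimple,
being a tensor product of semisimple representations in characteristic
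zero. So $\mathcal H$ is a semisimple $\Gamma$-module. The map
$$\mathcal H\to\HH^1(U_\kbar,V_\ell A),\qquad\psi\mapsto\psi_*\kappa(s),$$
is $\Gamma$-equivariant, and its image contains $W_\ell$.

Let $c\in\HH^1(U_\kbar,V_\ell A)^\Gamma$. By Lemma \ref{hodge}(c), $c$
lies in $W_\ell$. By semisimplicity, it is the image of an element of
$$\mathcal H^\Gamma=\Hom_K(A',A)\otimes\bbQ_\ell.$$
So $c$ is a $\bbQ_\ell$-linear combination of the classes
$\kappa(\psi(s))$ with $\psi\in\Hom_K(A',A)$. Since $\psi(s)\in A(K)$,
this proves the theorem.
\end{proof}

\begin{remark}\label{example}
Step 3 is needed, because $W$ may contain classes of degree $1$. Let $E$
be a quartic CM field. Let $A_1$ be a generic abelian eightfold with an
action of $E$ of signatures $(2,2)$ and $(4,0)$. It has four moduli and
satisfies (iii). Reversing the Hodge types at the definite place gives a
second such family $A_2$, with $\bbV(A_2)=\bbV(A_1)\otimes_EN$. Here $N$
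is a constant Hodge structure of rank one over $E$, with degrees
$0,0,1,-1$. Hence $W(A_2)=W(A_1)\otimes_EN$. Over a cover of the base on
which $A_1$ has a non-torsion section, $W(A_2)$ thus contains a copy of
$N$.
\end{remark}

\section{Applications}
\subsection{Divisors on fibrations}
The following lemma is known (compare \cite[\S5]{T2} and \cite{Qin}); we
include the short proof.

\begin{lemma}\label{leray}
Let $f:X\to S$ be a surjective morphism of smooth, projective,
geometrically connected $k$-varieties with geometrically connected
generic fibre $X_K$. Suppose that the Tate conjecture for divisors holds
for $S$ over $k$ and for $X_K$ over $K$, and that Conjecture \ref{tate}
holds for $\Pic^0(X_K)$. Then the Tate conjecture for divisors holds for
$X$.
\end{lemma}

\begin{proof}
Let $Y$ be smooth and projective, and $Y^\circ\subset Y$ a dense open
subset. The kernel of
$\HH^2(Y_\kbar,\bbQ_\ell(1))\to\HH^2(Y^\circ_\kbar,\bbQ_\ell(1))$ is
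spanned by divisor classes. It is a direct summand as a $\Gamma$-module:
indeed $\NS(Y_\kbar)\otimes\bbQ_\ell$ is a direct summand by the Hodge
index theorem, and $\Gamma$ acts on it through a finite group. The
cokernel has no invariants, as in \eqref{gysin}. So the Tate conjecture
for divisors holds for $Y$ if and only if it holds for $Y^\circ$.

We may thus replace $S$ by an open subset $U$ over which $f$ is smooth,
and $X$ by $f^{-1}(U)$. The Leray spectral sequence degenerates, and the
graded pieces of $\HH^2(X_\kbar,\bbQ_\ell(1))$ are
$$\HH^0(U_\kbar,R^2f_*\bbQ_\ell(1)),\qquad
\HH^1(U_\kbar,V_\ell\Pic^0(X_K)),\qquad\HH^2(U_\kbar,\bbQ_\ell(1)).$$
By the three hypotheses, the invariants in each piece are spanned by
images of classes of line bundles on $X$. For the middle piece, we use
that a multiple of any $K$-point of $\Pic^0(X_K)$ comes from a line
bundle. Subtracting such classes in turn from an invariant class gives
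the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{divisors}]
The Tate conjecture for divisors is trivial for curves, and holds for
abelian varieties by Faltings' theorem. Now apply Theorem \ref{main} and
Lemma \ref{leray}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $Y$ be a surface as in the statement, $L$ a very ample divisor on
$Y$, and $m$ a large integer. Let $X\to|mL|$ be the universal curve, and
$U\subset|mL|$ the locus of smooth members. The Jacobian of the generic
member is isogenous to $\Alb(Y)_K\times A$, where $A$ corresponds to the
vanishing cycles. The $\ell$-adic geometric monodromy of $A$ is open in
the symplectic group \cite[Th\'eor\`eme 5.10]{D3}, so
$\End(A_\Kbar)=\bbZ$. Both $\dim A$ and $\dim U$ are equal to
$m^2L^2/2+O(m)$.

For a smooth member $C$, the kernel of the Kodaira-Spencer map
$\HH^0(N_{C/Y})\to\HH^1(T_C)$ is the image of $\HH^0(T_{Y|C})$. For
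large $m$, this last space is $\HH^0(Y,T_Y)$, by Serre duality and Serre
vanishing. By the Torelli theorem, we get
$$\mu(A)\geq\dim U-h^0(T_Y).$$
So $\mu(A)>(1-\epsilon)\dim A$ for large $m$, and Conjecture \ref{tate}
holds for $A$ by assumption. It holds for the constant factor by Theorem
\ref{main}. By Lemma \ref{leray}, the Tate conjecture for divisors holds
for $X$. As $X$ is a projective bundle over $Y$, it holds for $Y$.
\end{proof}

\begin{remark}
If $Y$ is a K3 surface, this construction gives $\mu(A)=\dim A$, and the
holomorphic $2$-form of $Y$ gives a non-zero class of degree $1$ in $W$.
So Proposition \ref{vanishing} fails if equality is allowed in (ii).
\end{remark}

\subsection{Nagao's formula}

\begin{proof}[Proof of Theorem \ref{nagao}]
The largest local subsystem contained in $F^0$ is compatible with
shrinking $U$ and with finite \'etale covers. So, over a cover on which
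the simple factors of $A$ satisfy \eqref{simple}, every index $\tau$ is
non-unitary. By Proposition \ref{vanishing}, $W$ has degree $0$ over
that cover, and hence also over $U$. Thus $W=M$ by Lemma \ref{hodge}(b).

The absence of a unitary part also gives $\HH^0(U,\bbV)=0$, by the
theorem of the fixed part. So $A(U_\kbar)$ is finitely generated by the
Lang-N\'eron theorem, and the Kummer map is injective modulo torsion.
With Lemma \ref{reduce}, we obtain an isomorphism of $\Gamma$-modules
\begin{equation}\label{artin}
A(U_\kbar)\otimes\bbQ_\ell\cong W_\ell.
\end{equation}

Put $\HH^i_c=\HH^i_c(U_\kbar,(V_\ell A)^\vee)$. For all but finitely
many $\fp$, these groups are unramified at $\fp$ and agree with those of
the reduction. The trace formula gives
$$q^na(\fp)=\sum_{i=0}^{2n}(-1)^i\operatorname{tr}(\Frob_\fp\mid\HH^i_c).$$
By Poincar\'e duality, $\HH_c^{2n}=0$ and
$\HH_c^{2n-1}=\HH^1(U_\kbar,V_\ell A)^\vee(-n)$. By Deligne's theorem
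\cite[3.3.4]{D4}, the eigenvalues of Frobenius on $\HH^i_c$ have
absolute value at most $q^{(i+1)/2}$. So the terms with $i\leq2n-2$
contribute $O(q^{n-1/2})$. By Lemma \ref{hodge}(c), so does the kernel
of $\HH_c^{2n-1}\to W_\ell^\vee(-n)$. By \eqref{artin}, and since $\chi$
is real, the quotient $W_\ell^\vee(-n)$ contributes
$-q^n\chi(\Frob_\fp)$. This proves the first formula.

By the Chebotarev density theorem, the limit in the second formula
exists and equals the multiplicity of the trivial character in $\chi$.
This multiplicity is the rank of $A(K)$.
\end{proof}

\end{document}
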